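\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[left=3.1cm,right=3.1cm,bottom=4cm]{geometry}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\tr}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Vinogradov's mean value over function fields]{Sharp asymptotics for the moment curve over function fields: \\ Vinogradov's mean value below the critical exponent}
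\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{11T55, 11P55, 11D45, 42B10, 14G05}
\keywords{Vinogradov's mean value, paucity, moment curve, function fields, sharp restriction theory}

\begin{abstract}
We prove the asymptotic formula for Vinogradov's mean value of degree $d$ over $\Fq[t]$ in the whole subcritical range $s<d(d+1)/2$: the diagonal solutions dominate, with a power saving. The field $\Fq$ is fixed, large in terms of $d$, and of characteristic greater than $d$. In large characteristic we obtain the corresponding formula for equal sums of $s$ perfect $d$-th powers, for every $s<d$. Both ranges are best possible. The proof shows that a family of solutions whose dimension is close to that of the diagonal must be degenerate.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Setup}
Fix an integer $d\ge3$ and a finite field $\Fq$ of characteristic $p>d$. Let $I_n$ be the set of polynomials in $\Fq[t]$ of degree at most $n$, and put $N:=\#I_n=q^{n+1}$. The moment curve is parametrized by $\gamma(x):=(x,x^2,\dots,x^d)$. Vinogradov's mean value $J_{s,d}(N)$ is the number of solutions of
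\begin{equation}\label{E:vino}
\gamma(x_1)+\dots+\gamma(x_s)=\gamma(y_1)+\dots+\gamma(y_s),\qquad x_i,y_i\in I_n .
\end{equation}
We let $n\to\infty$. Implied constants may depend on $d$ and $q$.

A solution is \emph{diagonal} if $y$ is a rearrangement of $x$. If $M(x)$ denotes the number of distinct rearrangements of $x\in I_n^s$, then there are
\[
\sum_{x\in I_n^s}M(x)=s!\,N^s+O(N^{s-1})
\]
diagonal solutions. For $s\le d$, Newton's identities leave no others. Biswas, Carneiro, Flock, Madrid, Oliveira e Silva, Stovall and Tautges \cite{BCF} used this fact, with $n=0$ and $s=d$, to identify the optimal constant in the $L^2\to L^{2d}$ extension inequality over $\Fq$ with the mean of $M$. As $n$ grows, rearrangements are expected to govern every moment below the critical exponent $d(d+1)$. The following is the function field form of a folklore conjecture over the integers.

\begin{conjecture}\label{Conj}
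If $1\le s<d(d+1)/2$, then $J_{s,d}(N)\sim s!\,N^s$.
\end{conjecture}

Over $\mathbb Z$, Vaughan and Wooley \cite{VW} proved this for $s=d+1$. We are not aware of a published proof for any $s\ge d+2$, over either $\mathbb Z$ or $\Fq[t]$. Our main result establishes the conjecture for all $s$ once $q$ is large.

\begin{theorem}\label{T:main}
Let $r:=d(d+1)$ and $\delta:=1/(720r^3)$. Suppose that $p>d$ and $q\ge d^{720r^4}$. Then, for $1\le s<d(d+1)/2$,
\[
J_{s,d}(N)=s!\,N^s+O(N^{s-\delta}).
\]
Moreover, the system $\sum_{i\le s}(\gamma(x_i)-\gamma(y_i))=h$ has $O(N^{s-\delta})$ solutions in $I_n^{2s}$, uniformly in $h\ne0$.
\end{theorem}

The range of $s$ cannot be enlarged. The two sides of \eqref{E:vino} lie in the group $G:=I_n\times I_{2n}\times\dots\times I_{dn}$, so Cauchy--Schwarz gives $J_{s,d}(N)\ge N^{2s}/\#G$. For $s=d(d+1)/2$ this lower bound is $q^{\binom d2}N^s$, and $q^{\binom d2}>s!$.

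For $f:I_n\to\mathbb C$, define the extension $Ef(\chi):=\sum_{x\in I_n}f(x)\chi(\gamma(x))$ on the dual group $\widehat G$, which carries normalized counting measure.

\begin{corollary}\label{C:ext}
Under the hypotheses of Theorem~\ref{T:main}, let $f\neq0$, and let $T=(T_1,\dots,T_s)$ be i.i.d.\ with law $\theta:=|f|^2/\|f\|_{\ell^2}^2$. Then
\[
\|Ef\|_{L^{2s}(\widehat G)}^{2s}=\mathbb E_\theta[M(T)]\,\|f\|_{\ell^2}^{2s}+O\big(N^{s-\delta}\|f\|_{\ell^\infty}^{2s}\big).
\]
In particular, the optimal constant $A$ in $\|Ef\|_{L^{2s}}\le AN^{1/2}\|f\|_{\ell^\infty}$ satisfies $A^{2s}=s!+O(N^{-\delta})$.
\end{corollary}

By \cite[Theorem 3]{BCF}, when $s\ge2$ the factor $\mathbb E_\theta[M(T)]$ is largest exactly when $|f|$ is constant. Our method also applies if only the last equation in \eqref{E:vino} is kept.

\begin{theorem}\label{T:powers}
Let $r:=2d$ and $\delta:=1/(720r^3)$. Suppose that $p\ge720d^2r^3$ and $q\ge d^{720r^4}$. Then, for $1\le s<d$, the number of solutions in $I_n^{2s}$ of
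\[
x_1^d+\dots+x_s^d=y_1^d+\dots+y_s^d
\]
is $a_s\gcd(d,q-1)^sN^s+O(N^{s-\delta})$. Here $a_s=(2s-1)!!$ if $-1$ is a $d$-th power in $\Fq$, and $a_s=s!$ otherwise.
\end{theorem}

The same use of Cauchy--Schwarz shows that this fails for $s\ge d$. Over $\mathbb Z$, Salberger and Wooley \cite{SW} proved the corresponding statement when $d\ge(2s-1)^2$.

Both theorems follow from bounds for the dimension of families of solutions. Let $k$ be an algebraically closed field of characteristic $p>d$; characteristic zero is also allowed, with $1/p$ read as $0$. Let $S_n$ be the space of polynomials of degree at most $n$. We treat two cases together:
\begin{align*}
&\text{(V)}&\gamma(x)&=(x,\dots,x^d),& r&=d(d+1),& C&=\tbinom d2;\\
&\text{(W)}&\gamma(x)&=x^d,& r&=2d,& C&=d+d^2n/p.
\end{align*}
Given $c_1,\dots,c_m\in k^\times$, put $\Sigma(X):=\sum_ic_i\gamma(x_i)$ for $X=(x_1,\dots,x_m)$. A \emph{family} is an irreducible closed subvariety $V\subset S_n^m$ over $k$ on which $\Sigma$ is constant. A tuple $X$ is \emph{nondegenerate} if, for all $i\ne j$, we have $x_i\ne x_j$ in case (V), and $c_ix_i^d+c_jx_j^d\ne0$ in case (W).

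\begin{theorem}\label{T:half}
Let $m\le r$, let $V$ be a family, and let $V_i$ be the closure of its $i$-th projection. Then
\[
\dim V\le\frac12\sum_{i=1}^m\dim V_i+C.
\]
\end{theorem}

\begin{theorem}\label{T:gap}
Let $1\le m<r$, and let $V$ be a family containing a nondegenerate tuple. Then
\[
\dim V\le\frac m2(n+1)-\frac{n}{240r^3}+C+1 .
\]
\end{theorem}

The bound $J_{s,d}(N)\ll_\varepsilon N^{s+\varepsilon}$ for $s\le d(d+1)/2$ is the main conjecture in Vinogradov's mean value theorem. Over $\mathbb Z$ it was proved by Wooley \cite{Wcubic} for $d=3$ and by Bourgain, Demeter and Guth \cite{BDG} in general. Wooley \cite{Wnested} gave a second proof, which also covers function fields. For the parabola, Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and Li and Yung \cite{LY} recently found the sharp form of the loss in the weighted estimate, and Cushman, Demeter and Wu \cite{CDW} obtained a bound for arbitrary finite sets. Theorem~\ref{T:half} is a counterpart of such bounds with dimension in place of cardinality. These results do not separate the diagonal solutions from the rest. That requires going below the square-root barrier $N^s$, which is the content of Theorem~\ref{T:gap}. For earlier savings of this kind in the inhomogeneous system over $\mathbb Z$, see \cite{BH,Wsub}.

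The closest precedent for our method is the work of Sawin \cite{Sawin} on Waring's problem over $\Fq[t]$. He bounds the critical loci of exponential sums by tangent space computations, and obtains asymptotic formulae with more than $2d$ variables. The same critical loci appear below. Lemma~\ref{L:contact} adapts the classical argument on contact loci behind the reflexivity theorem of projective duality; see \cite{Kleiman}.

We do not prove Conjecture~\ref{Conj} over $\mathbb Z$ or for small $q$, and we obtain no asymptotic formula at the critical exponent.

\subsection{Outline of the proof}
The argument has three parts.
\begin{itemize}[leftmargin=1.6em]
\item \textbf{Section 3.} B\'ezout's inequality converts Theorem~\ref{T:gap} into the counting results. This is the only place where $q$ needs to be large.
\item \textbf{Section 4.} We choose a generic linear functional $P$ for which each $x_i$ is a critical point of $x\mapsto P(\gamma(x))$. Holding $P$ fixed produces a new family, whose excess over half the ambient dimension has essentially doubled. This proves Theorem~\ref{T:half}. We work with derivations rather than subvarieties, so inseparability causes no difficulty.
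\item \textbf{Section 5.} If $V$ has almost half the dimension, then $P$ is nearly generic among all functionals, and the tangent space of $V$ is nearly Lagrangian for the Hessian of $P$. This remains true after twisting $P$ by a polynomial $u$ of small degree. We choose $u$ to make the Hessian degenerate at $x_1$ but not at the other points. The result is a tangent vector that moves $x_1$ alone, which is impossible.
\end{itemize}

\section{Notation: derivations and binary forms}

We write $S_j$ for the polynomials of degree at most $j$ over whichever extension of $k$ is in use. When speaking of roots, degrees of factors and divisibility, we regard elements of $S_j$ as binary forms of degree $j$, so that $\infty$ may be a root. For $\kappa\ge0$ put
\[
G_\kappa:=\bigoplus_{j=1}^dS_{jn+\kappa}\ \text{ in case (V)},\qquad G_\kappa:=S_{dn+\kappa}\ \text{ in case (W)}.
\]
Primes on $\gamma$ denote derivatives in $x$. Thus $\gamma'(x)S_{n+\kappa}$ and $\gamma''(x)S_{2n+\kappa}$ lie in $G_\kappa$ when $x\in S_n$.

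Polynomials and functionals are identified with their vectors of coefficients. For such vectors, $\tr(a\mid b)$ is the transcendence degree of $k(a,b)$ over $k(b)$. If $F/E$ is a finitely generated extension with $E\supset k$, then $\g=\Der_E(F)$ is a finite-dimensional $F$-vector space closed under commutators. It acts coefficientwise, and $\g a:=\{\partial a:\partial\in\g\}$ is a subspace. Since $k$ is perfect,
\begin{equation}\label{E:rank}
\dim\Der_k(F)\,a\le\tr(a),\qquad\text{with equality if }F=k(a).
\end{equation}

Let $\kappa$ be odd, let $\beta$ be a linear functional on $S_{2n+\kappa}$ over an algebraically closed field, and let $0\ne u\in S_\kappa$. Define
\begin{gather*}
\Rad\beta:=\{v\in S_n:\beta(vS_{n+\kappa})=0\},\qquad \Lambda(\beta):=\{w\in S_{n+\kappa}:\beta(wS_n)=0\},\\
\Rad_u\beta:=\{v\in S_n:uv\in\Lambda(\beta)\}.
\end{gather*}
Then $\Rad_u\beta$ contains $\Rad\beta$, and it is the radical of the form $(v,w)\mapsto\beta(uvw)$ on $S_n$. The spaces $\Rad\beta$ and $\Lambda(\beta)$ are the two kernels of a single pairing, so
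\begin{equation}\label{E:dimLambda}
\dim\Lambda(\beta)=\dim\Rad\beta+\kappa .
\end{equation}

\begin{lemma}\label{L:apolar}
There is a nonzero form $g$ of degree $R\le n+(\kappa+1)/2$, whose roots are algebraic over $k(\beta)$, such that $\beta(gS_{2n+\kappa-R})=0$ and the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\Rad\beta=\{v\in S_n:g\mid v\}$.
\item If $u\mid g$ or $R\le n$, then $\Rad_u\beta=\{v\in S_n:g\mid uv\}$.
\item If $u\mid g$, then $\dim\Rad_u\beta\ge\dim\Rad\beta+\kappa/2$.
\item If $u$ has $\kappa$ distinct roots, and the evaluations at these roots are linearly independent on $\Lambda(\beta)$, then $\Rad_u\beta=\Rad\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta=0$ take $g=1$. Otherwise we use Sylvester's theorem \cite[Theorem 1.44]{IK}: the ideal of forms $w$ with $\beta(wS_{2n+\kappa-\deg w})=0$ is generated by two coprime forms $g,\tilde g$ whose degrees add up to $2n+\kappa+2$. This sum is odd, so we may assume $R:=\deg g<\deg\tilde g$. Then $g$ is determined by $\beta$ up to a scalar, and $\deg\tilde g>n$. This gives (i).

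For (ii), write $uv=ag+b\tilde g$, where $b$ has degree less than $\kappa$. If $u\mid g$, then $u\mid b$, so $b=0$. If $R\le n$, then $\deg\tilde g>n+\kappa$, and again $b=0$. In (iii) the two dimensions are $n+1-R+\kappa$ and $\max(0,n+1-R)$. In (iv), the space $u\Rad_u\beta$ has codimension $\kappa$ in $\Lambda(\beta)$, and we apply \eqref{E:dimLambda}.
\end{proof}

\section{Reduction to a dimension statement}

In this section we deduce the counting results from Theorem~\ref{T:gap}, applied with $k=\overline{\mathbb F}_q$.

\begin{proposition}\label{P:count}
Assume the hypotheses on $p$ and $q$ of Theorem~\ref{T:main} in case (V), and of Theorem~\ref{T:powers} in case (W). Let $1\le m<r$ and $c_i\in\Fq^\times$. Then, uniformly in $h$, there are $O(N^{m/2-\delta})$ nondegenerate $X\in I_n^m$ with $\Sigma(X)=h$.
\end{proposition}

\begin{proof}
Define the degree of an affine algebraic set as the sum of the degrees of its irreducible components. B\'ezout's inequality \cite[Proposition 2.3]{HS} states that intersecting such a set $Y$ with any number of hypersurfaces of degree at most $e$ gives a set of degree at most $e^{\dim Y}\deg Y$. Hence $\{\Sigma=h\}$ has degree at most $d^{r(n+1)}\le N^\delta$. Using the hypersurfaces $z^q=z$, one for each coordinate $z$, we also see that a component $V$ has at most $q^{\dim V}\deg V$ points over $\Fq$.

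If $V$ contains a nondegenerate tuple, then Theorem~\ref{T:gap} gives $\dim V\le\frac m2(n+1)-3\delta n+C+1$. In both cases $C\le\delta n+O(1)$. Summing over these components proves the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:main} and Corollary~\ref{C:ext}}]
We count the nondiagonal solutions of $\sum_i(\gamma(x_i)-\gamma(y_i))=h$; for $h\neq0$ these are all the solutions. Partition the $2s$ variables into blocks according to their values. There are $O(1)$ partitions. The coefficient of a block is the number of $x$'s in it minus the number of $y$'s, taken in $\Fq$. Suppose that $m$ blocks have nonzero coefficient and $m_0$ have coefficient zero. Then $m+2m_0\le2s$.

If $m\ge1$, Proposition~\ref{P:count} leaves $O(N^{m_0+m/2-\delta})=O(N^{s-\delta})$ solutions. If $m=0$ and the solution is not diagonal, then some block has at least $p\ge5$ elements. So $m_0\le s-1$, and there are $O(N^{s-1})$ solutions. This proves the theorem.

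By orthogonality, $\|Ef\|_{L^{2s}}^{2s}$ is the sum of $\prod_if(x_i)\overline{f(y_i)}$ over the solutions of \eqref{E:vino}. The diagonal solutions contribute $\mathbb E_\theta[M(T)]\|f\|_{\ell^2}^{2s}$, and the others contribute $O(N^{s-\delta}\|f\|_{\ell^\infty}^{2s})$. The same expansion shows that $A$ is attained at $f=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:powers}}]
Write the equation as $\sum_{i\le2s}c_ix_i^d=0$ with $c_i=\pm1$. From a solution, remove a maximal collection of disjoint cancelling pairs of terms. Each pair can be chosen in at most $dN$ ways. If any variables remain, they form a nondegenerate solution, so Proposition~\ref{P:count} bounds these cases by $O(N^{s-\delta})$. There are $a_s$ pairings in which every pair can cancel with nonzero entries. Each accounts for $\gcd(d,q-1)^sN^s+O(N^{s-1})$ solutions, and two different pairings share $O(N^{s-1})$ solutions. Every other pairing accounts for $O(N^{s-1})$ solutions.
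\end{proof}

\section{Differential reformulation}

We now replace dimensions by ranks of derivations. The data $k$, $n$, $m$ and $c_1,\dots,c_m$ stay fixed.

\begin{definition}
A \emph{configuration} consists of a finitely generated extension $F/E$, with $E\supset k$, and a tuple $X\in S_n^m$ over $F$ such that $\Sigma(X)$ has coefficients in $E$. With $\g:=\Der_E(F)$, its \emph{excess} is
\[
\dim\g X-\frac12\sum_{i=1}^m\dim\g x_i .
\]
\end{definition}

Differentiating $\Sigma(X)$ gives
\begin{equation}\label{E:tangent}
\sum_ic_i\gamma'(x_i)v_i=0\qquad\text{for all }v\in\g X .
\end{equation}

\subsection{Freezing a conormal vector}\label{S:freeze}
Take a configuration, an integer $\kappa\ge0$, and an $F$-subspace $K\subset G_\kappa^*$ that annihilates $\gamma'(x_i)\,\g x_i$ for every $i$. Choose a basis $(P_a)$ of $K$ and indeterminates $z_a$, and put
\[
P:=\sum_az_aP_a,\qquad F':=F((z_a)_a),\qquad\g':=\Der_E(F'),\qquad\h:=\{\eta\in\g':\eta P=0\},
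\]
where $F'$ is the field of rational functions in the $z_a$. The space $\g'$ is spanned over $F'$ by $\g$ and the $\partial/\partial z_a$. Since $\h=\Der_{E(P)}(F')$, the tuple $X$ and the extension $F'/E(P)$ form a new configuration. Let $\lambda$ be the codimension of $\g'P$ in $G_\kappa^*$.

\begin{lemma}\label{L:contact}
With this notation,
\begin{enumerate}[label=(\roman*)]
\item $\dim\h X\ge\dim\g X-\codim K+\lambda$;
\item $\frac r2\dim\h x_i\le\lambda+C$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivation $\partial/\partial z_a$ sends $(X,P)$ to $(0,P_a)$. Hence
\[
\dim\g X+\dim K\le\dim\g'(X,P)=\dim\g'P+\dim\h X,
\]
which is (i).

For (ii), write $x=x_i$ and $b=\dim\h x$, and assume $b\ge1$. Let $\W\subset G_\kappa$ be the annihilator of $\g'P$, so that $\dim\W=\lambda$. Take $\partial\in\g'$ and $\eta\in\h$. We have $\eta\partial P=[\eta,\partial]P\in\g'P$. For $w\in\W$ it follows that
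\[
\langle\partial P,\eta w\rangle=\eta\langle\partial P,w\rangle-\langle\eta\partial P,w\rangle=0 .
\]
So $\W$ is stable under $\h$. Next, $P$ annihilates the image of $\gamma(x)$ under every element of $\g'$, and therefore
\[
0=\partial\langle P,\eta\gamma(x)\rangle-\eta\langle P,\partial\gamma(x)\rangle-\langle P,[\partial,\eta]\gamma(x)\rangle=\langle\partial P,\eta\gamma(x)\rangle .
\]
We conclude that
\begin{equation}\label{E:osc}
\eta_1\cdots\eta_j\gamma(x)\in\W\qquad\text{for all }j\ge1\text{ and }\eta_1,\dots,\eta_j\in\h .
\end{equation}

In case (V), the vector in \eqref{E:osc} equals $\gamma^{(j)}(x)\prod_l(\eta_lx)$ plus an $F'[t]$-combination of $\gamma'(x),\dots,\gamma^{(j-1)}(x)$. The vectors $\gamma'(x),\dots,\gamma^{(d)}(x)$ are linearly independent over $F'[t]$, because $p>d$. The space $\h x$ contains polynomials of $b$ different degrees in $t$, so its $j$-fold products have at least $j(b-1)+1$ different degrees. Thus
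\[
\lambda\ge\sum_{j=1}^d\big(j(b-1)+1\big)=\frac r2\,b-\binom d2 .
\]

In case (W), extend scalars to the separable closure of $F'$, to which derivations extend uniquely. There $x$ is a scalar times a product of factors $(t^{p^e}-\zeta)^\nu$, one for each distinct finite root. At most $dn/p$ factors have degree at least $p/d$. The others have the form $(t-\zeta)^\nu$ with $d\nu<p$. Among the latter we can therefore find $b'\ge b-1-dn/p$ factors $(t-\zeta_l)^{\nu_l}$, together with derivations $\eta_l\in\h$, such that $\eta_l\zeta_l=1$ and $\eta_l\zeta_{l'}=0$ for $l'\ne l$.

For $1\le j\le d$, the polynomial $\eta_l^j(x^d)$ vanishes at $\zeta_l$ to order exactly $d\nu_l-j$. At each other $\zeta_{l'}$ it vanishes to order at least $d\nu_{l'}$. These $db'$ elements of $\W$ are linearly independent, so $\lambda\ge db-C$.
\end{proof}

\subsection{Doubling the excess}

\begin{proposition}\label{P:excess}
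If $m\le r$, then every configuration has excess at most $C$.
\end{proposition}

\begin{proof}
Excesses are half-integers bounded by $m(n+1)$, so some configuration has the largest excess $e$. Apply Section~\ref{S:freeze} to it, with $\kappa=0$ and with $K$ the full annihilator of $\sum_i\gamma'(x_i)\,\g x_i$. By \eqref{E:tangent},
\[
\codim K\le\sum_i\dim\g x_i-\dim\g X .
\]
Lemma~\ref{L:contact}(i) now gives $\dim\h X\ge2e+\lambda$. Since $m\le r$, Lemma~\ref{L:contact}(ii) gives $\frac12\sum_i\dim\h x_i\le\lambda+C$. The new configuration thus has excess at least $2e-C$. By maximality, $e\le C$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:half}}]
Take $E=k$ and $F=k(V)$, and let $X$ be the generic point of $V$. By \eqref{E:rank}, $\dim\g X=\dim V$ and $\dim\g x_i\le\dim V_i$.
\end{proof}

\begin{remark}
In case (V) the constant $C$ is optimal. When $m=r$, each component of $\{\Sigma=0\}$ has dimension at least $r(n+1)-\dim G_0=\frac r2(n+1)+\binom d2$.
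\end{remark}

\section{An extremal property of the diagonal}

This section proves Theorem~\ref{T:gap}. The case $m=1$ is trivial. If $n<30r^3$, or if some $x_i$ vanishes identically on $V$, the bound follows from Theorem~\ref{T:half}. We exclude these cases. Let $\kappa$ be the largest odd integer not exceeding $n/(30r^3)$, and put
\[
\mu:=r^2\kappa,\qquad L:=24r^3,\qquad\Delta:=\frac m2(n+1)-\dim V .
\]
Thus $n\ge30r\mu$ and $L\kappa=24r\mu$. The theorem follows if $\Delta+C>\kappa/8$, so we seek a contradiction from the assumption
\begin{equation}\label{E:assume}
\Delta+C\le\kappa/8 .
\end{equation}

\subsection{A nearly generic functional}
Let $E=k$ and $F=k(V)$, and let $X$ be the generic point of $V$, which is nondegenerate. Apply Section~\ref{S:freeze} with $K\subset G_\kappa^*$ the annihilator of $\sum_i\gamma'(x_i)S_{n+\kappa}$. Define functionals on $S_{2n+\kappa}$ by
\[
\beta_i(w):=\langle P,\gamma''(x_i)w\rangle,
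\]
and set
\[
\T:=\g'X,\qquad\R:=\bigoplus_i\Rad\beta_i,\qquad\R_u:=\bigoplus_i\Rad_u\beta_i .
\]
These are subspaces of $S_n^m$, and $\dim\T=\dim V$. We extend their scalars to an algebraic closure of $F'$. Let $g_i$ and $R_i$ be the form and degree that Lemma~\ref{L:apolar} attaches to $\beta_i$.

\begin{lemma}\label{L:generic}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $\tr(P)\ge\dim G_\kappa-\mu$.
\item $\dim(\T\cap\R)\le\frac12\dim\R+C$.
\item $\dim(\T\cap\R_u)\ge\frac12\dim\R_u-\Delta$ for every nonzero $u\in S_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:tangent}, $\codim K\le m(n+\kappa+1)-\dim V$. Lemma~\ref{L:contact} and Proposition~\ref{P:excess} then give
\[
\lambda-m\kappa-2\Delta\le\dim\h X\le\frac mr(\lambda+C)+C .
\]
Since $m\le r-1$, we get $\lambda/r\le m\kappa+2\Delta+2C\le r\kappa$. So $\lambda\le\mu$, and (i) follows from \eqref{E:rank}.

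For (ii) it is enough to work over $F'$. Apply $\partial\in\g'$ to the identity $\langle P,\gamma'(x_i)w\rangle=0$, where $w\in S_{n+\kappa}$ has coefficients in $k$. This gives
\[
\langle\partial P,\gamma'(x_i)w\rangle+\beta_i(w\,\partial x_i)=0 .
\]
Hence $\partial X\in\R$ if and only if $\partial P$ lies in the $F'$-span of $K$. In that case, subtracting a combination of the $\partial/\partial z_a$ turns $\partial$ into an element of $\h$ without changing $\partial X$. It follows that $\h X=\T\cap\R$, and in particular $\h x_i\subset\Rad\beta_i$. Proposition~\ref{P:excess} gives (ii).

For (iii), take $\partial,\partial'\in\g'$. Then
\[
0=\partial\partial'\Sigma(X)=\sum_ic_i\big(\gamma''(x_i)\,\partial x_i\,\partial'x_i+\gamma'(x_i)\,\partial\partial'x_i\big).
\]
Multiply by $u$ and apply $P$, which kills the terms involving $\gamma'$. We find that $\T$ is totally isotropic for the symmetric form $\sum_ic_i\beta_i(uv_iw_i)$ on $S_n^m$, whose radical is $\R_u$. Therefore
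\[
\dim\T-\dim(\T\cap\R_u)\le\tfrac12\big(m(n+1)-\dim\R_u\big),
\]
which is (iii).
\end{proof}

\subsection{Splitting the tangent space}
Parts (ii) and (iii) show that enlarging the radical forces new tangent vectors into it. The next lemma adds up this effect over many choices of $u$.

\begin{lemma}\label{L:split}
Let $1\in\CC\subset\{1,\dots,m\}$, and suppose that $R_i\le n$ for $i\in\CC\setminus\{1\}$. Let $u_1,\dots,u_L\in S_\kappa$ be pairwise coprime divisors of $g_1$ such that $\Rad_{u_l}\beta_j=\Rad\beta_j$ for all $l$ and all $j\notin\CC$. Then the space
\[
\T_\CC:=\{v\in\T:v_j\in\Rad\beta_j\text{ for all }j\notin\CC\}
\]
has dimension at least $3r\mu$.
\end{lemma}

\begin{proof}
Each $\T\cap\R_{u_l}$ lies in $\T_\CC$ and contains $\T\cap\R$. By Lemma~\ref{L:apolar}(iii), Lemma~\ref{L:generic} and \eqref{E:assume},
\[
\dim(\T\cap\R_{u_l})-\dim(\T\cap\R)\ge\kappa/4-\Delta-C\ge\kappa/8 .
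\]
It remains to check that the spaces $\R_{u_l}$ are linearly independent modulo $\R$, for then $\dim\T_\CC\ge L\kappa/8=3r\mu$.

Only the coordinates $i\in\CC$ matter. Suppose that $v^{(l)}\in\Rad_{u_l}\beta_i$ and $\sum_lv^{(l)}\in\Rad\beta_i$. By Lemma~\ref{L:apolar}(i) and (ii), $g_i$ divides $\sum_lv^{(l)}$ and each $u_lv^{(l)}$. So it also divides $v^{(l)}\prod_{l'\ne l}u_{l'}$. By coprimality $g_i\mid v^{(l)}$, that is, $v^{(l)}\in\Rad\beta_i$.
\end{proof}

\subsection{The moment curve: Proof of Theorem~\ref{T:gap} in case (V)}
We first use the genericity of $P$ to show that $\beta_1$ and $\beta_j$ have little in common. Let $Z$ be the set of distinct roots of $g_1$.

\begin{lemma}\label{L:pair}
We have $\#Z\ge n+1-\mu$, and $\dim\Rad\beta_i\le\mu$ for every $i$. For $j\ne1$, each nonzero $w\in\Lambda(\beta_j)$ vanishes at no more than $4\mu$ points of $Z$.
\end{lemma}

\begin{proof}
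Fix $j\ne1$, and put $Y:=(x_1,x_j)$ and $\xi:=x_j-x_1$, a nonzero element of $S_n$. Let $K_Y\subset G_\kappa^*$ be the annihilator of $\gamma'(x_1)S_{n+\kappa}+\gamma'(x_j)S_{n+\kappa}$. This sum is direct because $\xi\ne0$. As $\tr(Y)\le2(n+1)$, Lemma~\ref{L:generic}(i) gives
\begin{equation}\label{E:nearly}
P\in K_Y,\qquad\tr(P\mid Y)\ge\dim K_Y-\mu .
\end{equation}

Consider the linear map $\Theta$ on $K_Y$, defined over $k(Y)$, which sends a functional $Q$ to the pair $(\langle Q,\gamma''(x_1)\,\cdot\,\rangle,\langle Q,\gamma''(x_j)\,\cdot\,\rangle)$. Thus $\Theta P=(\beta_1,\beta_j)$. The annihilator of its image consists of the pairs $(w_1,w_2)$ such that
\[
\gamma''(x_1)w_1+\gamma''(x_j)w_2=\gamma'(x_1)y_1+\gamma'(x_j)y_2\qquad\text{for some }y_1,y_2\in S_{n+\kappa}.
\]
The first three coordinates of this identity show that
\[
\phi'(x_1)w_1+\phi'(x_j)w_2=\phi(x_1)y_1+\phi(x_j)y_2
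\]
for every quadratic $\phi(x)$ whose coefficients are polynomials in $t$. The choice $\phi=(x-x_1)(x-x_j)$ gives $w_1=w_2$. The choice $\phi=(x-x_1)^2$ gives $2w_2=\xi y_2$. So the image of $\Theta$ contains every pair of functionals whose sum vanishes on $\xi S_{n+\kappa}$.

In particular, the first component of $\Theta$ is surjective. Moreover, once the first component and the restriction of the second to $\xi S_{n+\kappa}$ are prescribed, the second still ranges over an affine space of dimension $n$. Let $\beta^\flat$ be the restriction of $\beta_j$ to $\xi S_{n+\kappa}$. From \eqref{E:nearly} and the additivity of transcendence degree,
\begin{equation}\label{E:two}
\tr(\beta_1\mid Y)\ge2n+\kappa+1-\mu,\qquad\tr(\beta_j\mid Y,\beta_1,\beta^\flat)\ge n-\mu .
\end{equation}

Let $Z'$ be the set of points of $Z$ that are not roots of $\xi$. Up to a scalar, $g_1$ has transcendence degree at most $\#Z'$ over $k(Y)$. Given $g_1$, the functional $\beta_1$ lies in a space of dimension $R_1\le n+\kappa$. The first bound in \eqref{E:two} therefore gives $\#Z'\ge n+1-\mu$. It follows that $\#(Z\setminus Z')\le\kappa+\mu$ and $R_1\ge n+1-\mu$. By Lemma~\ref{L:apolar}(i), $\dim\Rad\beta_1\le\mu$, and by symmetry the same holds for every $\beta_i$.

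Now let $0\ne w\in\Lambda(\beta_j)$ vanish at $\ell$ points of $Z'$, and let $\ell':=\deg\gcd(w,\xi)$. Then $w$ has a factor of degree $\ell+\ell'$ that is algebraic over $k(Y,\beta_1)$. Up to a scalar, $w$ thus has transcendence degree at most $n+\kappa-\ell-\ell'$ over that field. The data $Y$, $\beta^\flat$ and $w$ determine $\beta_j$ on
\[
\xi S_{n+\kappa}+wS_n=\gcd(w,\xi)\,S_{2n+\kappa-\ell'},
\]
a subspace of codimension $\ell'$. The second bound in \eqref{E:two} gives $n-\mu\le n+\kappa-\ell$. Hence $w$ vanishes at no more than $2(\kappa+\mu)\le4\mu$ points of $Z$.
\end{proof}

We now choose disjoint sets $Z_1,\dots,Z_L\subset Z$ of size $\kappa$, one point at a time. We require the evaluations at the points of each $Z_l$ to be linearly independent on $\Lambda(\beta_j)$ for every $j\ne1$.

Suppose that the current set has fewer than $\kappa$ points. By \eqref{E:dimLambda}, each $\Lambda(\beta_j)$ contains some $w_j\ne0$ vanishing on it. We may add any unused point at which no $w_j$ vanishes. By Lemma~\ref{L:pair}, at most $4r\mu+L\kappa=28r\mu$ points are ruled out, while $\#Z\ge n+1-\mu>28r\mu$. So the construction succeeds.

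Let $u_l\in S_\kappa$ have the points of $Z_l$ as its roots. By Lemma~\ref{L:apolar}(iv), we may apply Lemma~\ref{L:split} with $\CC=\{1\}$. This gives
\[
\dim\T_{\{1\}}\ge3r\mu>\sum_{j\ne1}\dim\Rad\beta_j .
\]
Hence some nonzero $v\in\T$ has $v_j=0$ for all $j\ne1$. But the first coordinate of \eqref{E:tangent} reads $\sum_ic_iv_i=0$. This is the desired contradiction.\qed

\subsection{A single power: Proof of Theorem~\ref{T:gap} in case (W)}
Here $\beta_i$ vanishes on $x_iS_{n+\kappa}$, so $x_i\in\Rad\beta_i$. Thus $g_i\mid x_i$ and $R_i\le n$. The functional $P$ annihilates $x_i^{d-2}g_iS_{2n+\kappa-R_i}$, a space defined over the algebraic closure of $k(x_i)$. Lemma~\ref{L:generic}(i) therefore gives
\[
\tr(x_i)+R_i\ge2n+\kappa+1-\mu .
\]
Since $\tr(x_i)\le n+1$, we get $\dim\Rad\beta_i=n+1-R_i\le\mu$. The form $x_i$ has at least $\tr(x_i)-1$ distinct roots, so $g_i$ has at least
\[
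\tr(x_i)-1-(n-R_i)\ge n+1-\mu
\]
distinct roots.

For $i\ne j$, put $\ell_{ij}:=n-\deg\gcd(x_i,x_j)$, the degree of the rational function $x_i/x_j$. Then $\tr(x_i,x_j)\le n+\ell_{ij}+2$. Also, $P$ annihilates $x_i^{d-1}S_{n+\kappa}+x_j^{d-1}S_{n+\kappa}$, which has dimension
\[
n+\kappa+1+\min\big(n+\kappa+1,(d-1)\ell_{ij}\big).
\]
Lemma~\ref{L:generic}(i) gives $\min(n,(d-1)\ell_{ij})\le\ell_{ij}+\mu$. As $d\ge3$, either $\ell_{ij}\le\mu$ or $\ell_{ij}\ge n-\mu$. Because $\ell_{ij}$ satisfies the triangle inequality and $n>3\mu$, the condition $\ell_{ij}\le\mu$ defines an equivalence relation on $\{1,\dots,m\}$.

We claim that $\sum_{i\in\CC}c_ix_i^d=0$ for each equivalence class $\CC$. After relabelling, assume $1\in\CC$. At most $r\mu$ roots of $g_1$ are roots of some $x_j$ with $j\notin\CC$. From the others we can form $L$ pairwise coprime divisors $u_l$ of $g_1$ of degree $\kappa$. Each is coprime to $g_j$ for $j\notin\CC$. By Lemma~\ref{L:apolar}(i) and (ii), Lemma~\ref{L:split} applies, and $\dim\T_\CC\ge3r\mu$.

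On $\T_\CC$ we now impose the conditions
\[
v_j=0\quad(j\notin\CC),\qquad v_jx_1=v_1x_j\quad(j\in\CC\setminus\{1\}).
\]
Each condition of the first kind has codimension at most $\mu$. Each of the second kind has codimension at most $2\mu+1$. Indeed, write $x_j/x_1=a'/a$ with $a,a'\in S_{\ell_{1j}}$; then for $v=\partial X$,
\[
v_jx_1-v_1x_j=x_1^2\,\partial(a'/a)\in x_1^2a^{-2}S_{2\ell_{1j}} .
\]
The total codimension is less than $3r\mu$, so some nonzero $v$ satisfies all the conditions. It has $v_1\neq0$, and \eqref{E:tangent} becomes
\[
d\,\frac{v_1}{x_1}\sum_{i\in\CC}c_ix_i^d=0 .
\]
This proves the claim.

Since $X$ is nondegenerate and no $x_i$ is zero, every class has at least three elements. Within a class, one polynomial determines each of the others up to $2\mu+1\le3\mu$ parameters. Thus $\dim V\le\frac m3(n+1)+3m\mu$, and
\[
\Delta\ge m\Big(\frac{n+1}6-3\mu\Big)>\kappa .
\]
This contradicts \eqref{E:assume} and completes the proof.\qed

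\begin{remark}
The hypothesis $d\ge3$ in Theorem~\ref{T:gap} is needed. For $d=2$, $p>3$ and $(c_i)=(1,-3,3,-1)$, the four-term arithmetic progressions in $S_n$ form a family of dimension $2(n+1)$ that contains nondegenerate tuples. In case (V), the hypothesis enters only through the choice of a quadratic $\phi$ in Lemma~\ref{L:pair}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCF} C. Biswas, E. Carneiro, T. C. Flock, J. Madrid, D. Oliveira e Silva, B. Stovall and J. Tautges, \emph{Sharp endpoint extension inequalities for the moment curve on finite fields II: an extremal property of the uniform distribution}, arXiv:2609.29882.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BH} J. Brandes and K. Hughes, \emph{On the inhomogeneous Vinogradov system}, Bull. Aust. Math. Soc. \textbf{106} (2022), 396--403.

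\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{HS} J. Heintz and C.-P. Schnorr, \emph{Testing polynomials which are easy to compute}, in Logic and Algorithmic, Monogr. Enseign. Math. \textbf{30}, Geneva, 1982, 237--254.

\bibitem{IK} A. Iarrobino and V. Kanev, \emph{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. \textbf{1721}, Springer, 1999.

\bibitem{Kleiman} S. L. Kleiman, \emph{Tangency and duality}, in Proceedings of the 1984 Vancouver conference in algebraic geometry, CMS Conf. Proc. \textbf{6}, 1986, 163--225.

\bibitem{LY} Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.

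\bibitem{SW} P. Salberger and T. D. Wooley, \emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums}, J. Lond. Math. Soc. (2) \textbf{82} (2010), 317--342.

\bibitem{Sawin} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, preprint, 2024.

\bibitem{VW} R. C. Vaughan and T. D. Wooley, \emph{A special case of Vinogradov's mean value theorem}, Acta Arith. \textbf{79} (1997), 193--204.

\bibitem{Wcubic} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.

\bibitem{Wnested} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 942--1016.

\bibitem{Wsub} T. D. Wooley, \emph{Subconvexity in inhomogeneous Vinogradov systems}, Q. J. Math. \textbf{74} (2023), 389--418.

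\end{thebibliography}

\end{document}
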